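# Global well-posedness and scattering for the three-dimensional Euler–Maxwell system in Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem for the one-fluid Euler–Maxwell system in $\mathbb R^3$, for irrotational perturbations of the constant equilibrium. First, we prove that data which are small in $H^N(\mathbb R^3)$, $N$ large, generate global solutions. Second, we prove that these solutions scatter in $H^N$. No weight, further integrability or symmetry is assumed. This removes the spatial localization required by Germain and Masmoudi (Ann. Sci. Éc. Norm. Supér. 47 (2014)) and by Ionescu and Pausader (J. Eur. Math. Soc. 16 (2014)).

## 1. Introduction

We study the Cauchy problem in $H^N(\mathbb R^3)$ for the Euler–Maxwell system

$$
\begin{aligned}
&\partial_tn+\operatorname{div}((1+n)v)=0, &&\partial_tB+\operatorname{curl}E=0,\\
&\partial_tv+v\cdot\nabla v+\nabla H(n)+E+v\times B=0,\qquad &&\partial_tE-\operatorname{curl}B=(1+n)v,
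\end{aligned}\tag{1.1}
$$

under the constraints

$$
\operatorname{div}E+n=0,\qquad B=\operatorname{curl}v,\tag{1.2}
$$

which are propagated by the flow. The system describes an electron fluid of density $1+n$ and velocity $v$ in a fixed ion background. The enthalpy $H$ is smooth, with $H(0)=0$ and $H'(0)=c^2$. The sound speed $c\in(0,1)$ is below the speed of light. The second constraint expresses irrotationality.

Guo [11] discovered that dispersion prevents shock formation for small, localized, irrotational solutions of the Euler–Poisson system. Germain and Masmoudi [10] obtained global solutions of (1.1)–(1.2) under a generic condition on the parameters, which Ionescu and Pausader [18] removed. Guo, Ionescu and Pausader [12] treated the two-fluid model, Deng, Ionescu and Pausader [8] treated two dimensions, and Ionescu and Lie [17] obtained long-time solutions with vorticity. For Klein–Gordon systems with several speeds, see also [7, 9]. All of these works assume that the data decay in space. As far as we know, global existence for data that are merely small in a Sobolev space has remained open.

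Global problems with non-localized data have been studied by Ifrim and Tataru for cubic equations, starting with [15]. For resonant quadratic semilinear systems in three dimensions, Candy and Herr [6] used angular regularity, and Borges and Chan [5] used radial symmetry. Recently Bejenaru, Borges and Chan [2] transferred trilinear restriction estimates [1, 3] to adapted function spaces and applied them to the quadratic Schrödinger equation. Their work is the closest to our Section 3, although we do not use its results.

The system (1.1) is quasilinear, quadratic and resonant. Its dispersion relations are

$$
\Lambda_e(\xi)=(1+c^2|\xi|^2)^{1/2},\qquad \Lambda_b(\xi)=(1+|\xi|^2)^{1/2},
$$

and the resonance functions

$$
\Lambda_b(\xi+k)-\Lambda_b(\xi)-\Lambda_e(k),\qquad \Lambda_b(\xi+k)-\Lambda_e(\xi)-\Lambda_e(k)\tag{1.3}
$$

vanish on hypersurfaces. Without weights, Strichartz estimates and normal forms do not control these interactions.

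We start from the treatment of the fifth-order KP-I equation by Li, Yan and Zhang [21, Lemma 3.1], which goes back to Ionescu, Kenig and Tataru [16]; compare also [4]. Near the resonant set they use the Cauchy–Schwarz inequality and a change of variables whose Jacobian is bounded below. We apply this argument in phase space to *two* interactions separated by a time $T$, pairing wave packets as in [23, 25]. The Jacobian then yields a gain $T^{-1/2}$, and hence global estimates.

The Jacobian vanishes at collinear frequencies, where we use a Whitney decomposition as in [24]. At space-time resonances, part of the solution has to be estimated separately. The quasilinear terms are handled by normal forms and a modified energy [14, 22].

We now fix notation. Constants may depend on $c$, $H$ and $N$, but exponents denoted by $C$ never depend on $N$. The function $\chi$ is smooth, radial and nonincreasing, equals $1$ on the unit ball, and vanishes outside its double. We write $f_P=\Delta_Pf$, $P=1,2,4,\dots$, for the Littlewood–Paley pieces. The *spectrum* of $f$ is the support of its spatial Fourier transform. Once an axis is chosen, we write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$.

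A *wave with phase $h$* is a function $w:\mathbb R\to L^2$, measured through its profile $e^{ith(D)}w(t)$. The norm $\|w\|_{V^r}$ is the supremum norm plus the $r$-variation of the profile. We put

$$
\mathcal D_hF=\int_0^te^{-i(t-s)h(D)}F(s)\,ds .
$$

The operator $Q_{\le\mu}$ has symbol $\chi((\tau+h(\xi))/\mu)$, and $Q_\mu=Q_{\le\mu}-Q_{\le\mu/2}$.

A *step wave* is a finite sum $w=\sum_j1_{I_j}(t)e^{-ith(D)}f_j$ with disjoint bounded intervals $I_j$. We set

$$
[w]_r=\big\|\|f_j\|_2\big\|_{\ell^r},\qquad [w]=[w]_2,\qquad \|w\|_{(\delta)}=[w]^{1-\delta}[w]_\infty^\delta,\qquad w^\natural=\Big(\sum_j|\hat f_j|^2\Big)^{1/2}.
$$

Note that $\|w\|_{(\delta)}$ decreases with $\delta$. These quantities are invariant under the *shifts* $w\mapsto e^{-ish(D)}w(t-s,x-x_0)$. Since $Q_{\le\mu}$ is an average of shifts with bounded total mass, it may be discarded in estimates for step waves.

Our results are the following.

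**Theorem 1.1** (Global well-posedness). *Let $N$ be a sufficiently large integer. Suppose that $(n_0,v_0,E_0,B_0)$ satisfies (1.2) and that its $H^N(\mathbb R^3)$ norm $\epsilon_0$ is sufficiently small. Then (1.1) has a unique solution in $C(\mathbb R;H^N)$ with these data, and*

$$
\|(n,v,E,B)\|_{L^\infty_tH^N}+\|(n,v,E,B)\|_{L^2_tW^{1,\infty}}\lesssim\epsilon_0 .
$$

**Remark 1.** The hypothesis is translation invariant, and every $c\in(0,1)$ is allowed. We make no attempt to optimize $N$.

**Theorem 1.2** (Scattering). *As $t\to\pm\infty$, the solution of Theorem 1.1 is asymptotic in $H^N$ to a solution of the linearization of (1.1)–(1.2) at zero.*

Section 2 collects preliminary lemmas. Section 3 proves the trilinear estimate at unit scale, and Section 4 applies it to the Euler–Maxwell phases. The two theorems are proved in Sections 5 and 6.

## 2. Preliminaries

**Lemma 2.1.** *Let $1<r<\infty$.*

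1. *Step waves satisfy $\|w\|_{V^r}\lesssim[w]_r$ and $\|(1-Q_{\le\mu})w\|_{L^r_tL^2_x}\lesssim\mu^{-1/r}[w]_r$.*
2. *If $\|w\|_{V^r}\le1$ and $w$ has bounded time support, then $w=\sum_{n\ge0}w_n$ almost everywhere. Here $w_n$ is a step wave with $O(2^{nr})$ steps and $[w_n]_\infty\lesssim2^{-n}$, and its spectrum lies in that of $w$.*
3. *$\|\mathcal D_hF\|_{V^r}\lesssim\sup\{|\int F\bar w\,dxdt|:[w]_{r'}\le1\}$.*
4. *If $w\in L^2_{t,x}$, then $\|w\|_{V^r}\lesssim\sum_{\mu\in2^{\mathbb Z}}\mu^{1/r}\|Q_\mu w\|_{L^r_tL^2_x}$.*

These are standard properties of $V^r$; see [13, Section 2]. By (2), a multilinear estimate in terms of $\|\cdot\|_{(\delta)}$ extends to $V^p$ when $p(1-\delta)<2$. An estimate in terms of $[\cdot]_r$ extends to $V^p$ when $p<r$.

**Lemma 2.2.** *Let $u,w$ be step waves with phases $h,\tilde h$.*

1. *Let $h\in\{\pm\Lambda_e,\pm\Lambda_b\}$, let the spectrum of $u$ lie in $|\xi|\lesssim P$, and let $2\le q,r<\infty$ with $2/q+3/r\le3/2$. Then $\|u\|_{L^q_tL^r_x}\lesssim P^C[u]_q$.*
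2. *Suppose that, for each $\xi_1$, the slice of the spectrum of $u$ lies in a disc of bounded radius. Suppose that, on a neighborhood of this disc, $Rh(\xi_1,\cdot)$ has a uniformly definite Hessian and bounded derivatives of order at least two. Then $\|u\|_{L^4_{t,x'}L^2_{x_1}}\lesssim R^{1/4}[u]_4$.*
3. *If the spectra lie in convex sets on which $|\partial_1h(\xi)-\partial_1\tilde h(\eta)|\ge d$, then*
$$
\|uw\|_{L^2_{t,x}}\lesssim d^{-1/2}\|u^\natural\|_{L^1_{\xi'}L^2_{\xi_1}}[w].
$$
*This also holds in two space dimensions.*

**Proof.** It suffices to treat free waves and then sum over the steps, using Minkowski's inequality in (3). Part (1) is the Klein–Gordon Strichartz estimate [20]. Part (2) follows from Plancherel's theorem in $x_1$ and the two-dimensional Strichartz estimate. For (3), fix $\xi'$ and change variables from $(\xi_1,\eta_1)$ to $(\xi_1+\eta_1,h+\tilde h)$. Then apply Plancherel's theorem and integrate in $\xi'$. $\square$

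For $\Gamma\subset\mathbb R^2$, let $u_\Gamma$ be the part of $u$ with spectrum *over* $\Gamma$, that is, with $\xi'/\xi_1\in\Gamma$. A *Whitney pair* $\nu=(\Gamma,\Gamma')$ consists of two dyadic squares of equal size which do not touch, but whose parents do.

**Lemma 2.3.** *Let $\beta_\nu(u,w)\ge0$ be defined for step waves with spectra over $\Gamma,\Gamma'$, and be countably subadditive in each argument. Suppose that for some $\kappa>0$,*

$$
\beta_\nu(u,w)\le\varrho^\kappa\|u\|_{(\delta)}\|w\|_{(\delta)}
$$

*whenever one spectrum lies over a dyadic subsquare of relative side $\varrho\le1$. If $r(1-\delta)>1$, then*

$$
\|\beta_\nu(u_\Gamma,w_{\Gamma'})\|_{\ell^r_\nu}\lesssim\|u\|_{(\delta)}\|w\|_{(\delta)} .
$$

**Proof.** Put $\mathfrak m(E)=[u_E]^2$ and $s=r(1-\delta)>1$. Let $\Gamma^0=\Gamma$, and let $\Gamma^{j+1}$ be a child of $\Gamma^j$ of largest measure, with one choice fixed for each square. Since $(x+y)^s-x^s-y^s\gtrsim y^s$ for $x\ge y\ge0$,

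$$
\mathfrak m(\Gamma\setminus\Gamma^1)^s\lesssim\mathfrak m(\Gamma)^s-\sum_{\text{children }\tilde\Gamma}\mathfrak m(\tilde\Gamma)^s .
$$

The right side telescopes, and $\Gamma\mapsto\Gamma^j$ is injective. Hence $\sum_\Gamma\mathfrak m(\Gamma^j\setminus\Gamma^{j+1})^s\lesssim[u]^{2s}$ for every $j$.

Write $u_\Gamma=\sum_ju_{\Gamma^j\setminus\Gamma^{j+1}}$, and decompose $w_{\Gamma'}$ in the same way. The term with indices $j,j'$ carries the factor $2^{-\kappa\max(j,j')}$. Hölder's inequality in $\ell^{2r}\times\ell^{2r}$ finishes the proof. $\square$

**Lemma 2.4.** *Let $\theta_\nu\lesssim1$ be dyadic numbers and $\omega_\nu$ unit vectors. Assume that the $\omega_\nu$ with $\theta_\nu=\theta$ are $\theta$-separated. Let*

$$
B_\nu=\{k:|k\cdot\omega_\nu-s_\nu|\lesssim\theta_\nu^2,\ |k\times\omega_\nu|\lesssim\theta_\nu\},
$$

*with arbitrary $s_\nu\in\mathbb R$. Then, taking $\omega_\nu$ as the axis in the $\nu$-th term,*

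$$
\sum_\nu\big(\theta_\nu^{-1}\|1_{B_\nu}f\|_{L^1_{k'}L^2_{k_1}}\big)^{20}\lesssim\|f\|_2^{20}.
$$

**Proof.** By duality, it suffices to bound $\langle f,g_\nu\rangle$ in $\ell^{20}$, where $g_\nu$ is supported in $B_\nu$ and $\|g_\nu\|_{L^\infty_{k'}L^2_{k_1}}\le\theta_\nu^{-1}$. For $\theta_{\nu'}\le\theta_\nu$, put

$$
d(\nu,\nu')=d(\nu',\nu)=\max\big(\theta_\nu/\theta_{\nu'},\ |\omega_\nu\times\omega_{\nu'}|/\theta_\nu\big).
$$

The projection of $B_\nu\cap B_{\nu'}$ along $\omega_\nu$ has diameter $O(\theta_{\nu'})$. It also lies in a strip of width $O(\theta_\nu^2/|\omega_\nu\times\omega_{\nu'}|)$. Its area is therefore $O(\theta_\nu^2/d)$, and so $|\langle g_\nu,g_{\nu'}\rangle|\lesssim d^{-1/2}$.

For fixed $\nu$, there are $O(D^4)$ indices $\nu'$ with $d\le D$. Thus the rows of the Gram matrix are bounded in $\ell^{10}$, and the matrix maps $\ell^{20/19}$ to $\ell^{20}$. The claim follows by the $TT^*$ argument. $\square$

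## 3. $L^2$-trilinear estimates

In this section $0<\epsilon\le1$. The functions $G,g,h,g_1,g_2$ are real and smooth on a fixed ball about $0$, with bounded derivatives of every positive order. We call $(G,g,h)$ *admissible* if

$$
|\nabla^2h(0)[\mathbf n,\mathbf n]|\gtrsim1,\qquad \mathbf n=(\nabla G-\epsilon\nabla h)(0)\times(\nabla g-\nabla h)(0).\tag{3.1}
$$

In particular, $\nabla G-\epsilon\nabla g$ and $\nabla G-\epsilon\nabla h$ have size $\sim1$ near $0$. We fix a small $\rho>0$, depending only on these bounds, and put $\chi_\rho=\chi(D/\rho)$. A *modulated free wave* is a free wave multiplied by $e^{it\sigma}$, $\sigma\in\mathbb R$.

**Lemma 3.1.** *Let $(G,g,h)$ be admissible. Let $a,\tilde a$ be modulated free waves with phase $G/\epsilon$ and $L^2_x$ norm $\epsilon^{-1/2}$. Let $u,\tilde u$ be modulated free waves with phase $g$ and $L^2_x$ norm $1$. Assume that all spectra lie in $B(0,2\rho)$.*

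*Let $T\ge1$, and let $\phi,\tilde\phi$ be bump functions adapted to intervals of length $\sim T$ at distance $\sim T$. Then*

$$
\Big|\Big\langle\int\phi\,e^{ith(D)}\chi_\rho(au)\,dt,\int\tilde\phi\,e^{ith(D)}\chi_\rho(\tilde a\tilde u)\,dt\Big\rangle\Big|\lesssim T^{-1/2}.\tag{3.2}
$$

**Proof.** For bounded $T$ this follows from Lemma 2.2(3), so let $T$ be large. Put

$$
z=(t,x),\qquad \zeta(\xi)=(-h(\xi),\xi),\qquad F_a=\epsilon\tau+G(\xi),\qquad F_u=\tau+g(\xi).
$$

Up to a constant, the inner product in (3.2) equals

$$
\iint\phi(t)\tilde\phi(\tilde t)K(\tilde z-z)(au)(z)\overline{(\tilde a\tilde u)(\tilde z)}\,dz\,d\tilde z,\qquad K(z)=\int e^{iz\cdot\zeta(\xi)}\chi(\xi/\rho)^2d\xi .\tag{3.3}
$$

*Localization.* Partition $x$ and $\tilde x$ smoothly into cubes of side $T$. On each cube, multiply each wave by a Schwartz function adapted to that space-time cube, bounded below there and with Fourier support in $B(0,1/T)$. Absorb the reciprocals into the amplitude.

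Each resulting function has Fourier support within $O(1/T)$ of a level set of $F_a$ or $F_u$. Its $L^2(\mathbb R^4)$ norm is $O(T^{1/2})$. For $a$ with small $\epsilon$, this follows from Plancherel's theorem on the hyperplanes $x_j=\text{const}$, with $j$ chosen so that $|\partial_jG|\gtrsim1$. For $u$ and $\tilde u$, the same bound holds for the $\ell^2$ sum over all cubes.

The kernel decays rapidly when $|\tilde x-x|\gg T$. It therefore suffices to bound the localized integral by $T^{-5/2}$ when the four functions are normalized in $L^2(\mathbb R^4)$.

*Wave packets.* Let $r=T^{-1/2}$. Cover each Fourier support by boxes of size $r\times r\times r\times r^2$ and expand in Fourier series. Each function becomes an $\ell^2$-normalized sum of packets $T^{-5/4}e^{iz\cdot\zeta_*}\varphi(z)$ with the following properties:

- The points $\zeta_*$ form an $r$-separated subset of the level set.
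- We have $|\partial^\alpha\varphi|\lesssim r^{|\alpha|}\omega$. The weight $\omega$ decays rapidly away from a tube of radius $1/r$, length $T$ and direction $\nabla F(\zeta_*)$.
- For fixed $\zeta_*$, the sum of the weights is $O(1)$.

Insert four packets in (3.3). The phase of the integral in $(z,\tilde z,\xi)$ is

$$
(\tilde z-z)\cdot\zeta(\xi)+z\cdot(\zeta_a+\zeta_u)-\tilde z\cdot(\tilde\zeta_a+\tilde\zeta_u).
$$

Its derivatives of order at least two are bounded in the variables $(rz,r\tilde z,\xi/r)$. Integration by parts bounds the contribution by

$$
T^{-5}\!\!\iiint\frac{(\omega_a\omega_u)(z)\,(\tilde\omega_a\tilde\omega_u)(\tilde z)\ dz\,d\tilde z\,d\xi}{\big\langle\frac{\zeta(\xi)-\zeta_a-\zeta_u}{r}\big\rangle^{7}\big\langle\frac{\zeta(\xi)-\tilde\zeta_a-\tilde\zeta_u}{r}\big\rangle^{7}\big\langle r(\tilde x-x-(\tilde t-t)\nabla h(\xi))\big\rangle^{4}},\tag{3.4}
$$

where the integral is over the support of the amplitude.

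*Cauchy–Schwarz and the Jacobian.* Apply Schur's test between the packets of $(a,\tilde u)$ and those of $(u,\tilde a)$. By symmetry, it suffices to fix the first pair and sum (3.4) over the second. This sum removes $\omega_u\tilde\omega_a$. It also replaces the first two factors in the denominator by

$$
\langle(F_u(\zeta(\xi)-\zeta_a)-s_1)/r\rangle^2\,\langle(F_a(\zeta(\xi)-\tilde\zeta_u)-s_2)/r\rangle^2,
$$

where $s_1,s_2$ are the values of the corresponding level sets.

Integrate along the lines $z=z_0+T\alpha\nabla F_a(\zeta_a)$ and $\tilde z=\tilde z_0+T\tilde\alpha\nabla F_u(\tilde\zeta_u)$, using the change of variables

$$
(\alpha,\tilde\alpha,\xi)\mapsto\Big(F_u(\zeta(\xi)-\zeta_a),\ F_a(\zeta(\xi)-\tilde\zeta_u),\ T^{-1}\big(\tilde x-x-(\tilde t-t)\nabla h(\xi)\big)\Big).
$$

Let $\mathbf a,\mathbf b$ be the two factors of $\mathbf n$ in (3.1), and let $s=(\tilde t-t)/T$, so that $|s|\sim1$. Up to $O(\rho)$, the Jacobian is

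$$
\det\begin{pmatrix}0&0&\mathbf b^{\mathsf T}\\0&0&\mathbf a^{\mathsf T}\\-\mathbf a&\mathbf b&-s\nabla^2h(0)\end{pmatrix}=\pm s\,\nabla^2h(0)[\mathbf n,\mathbf n].
$$

It is thus bounded away from zero. The domain has bounded diameter and the second derivatives are bounded, so the map has bounded multiplicity.

The integral along the two lines and in $\xi$ is therefore $O(T^2r^5)$. The two transverse integrations contribute $r^{-6}$. The total is $T^{-5}T^2r^{-1}=T^{-5/2}$, as required. $\square$

For dyadic time intervals of equal length $T\ge1$, write $I\sim I'$ if they do not touch but their parents do. We use the notation $[\cdot]$ also for step functions with values in a Hilbert space.

**Lemma 3.2.** *Let $\mathcal A(t)$ be a bounded, piecewise strongly continuous family of operators on a Hilbert space, vanishing for large $|t|$. Suppose that both $\mathcal A$ and $\mathcal A^*$ satisfy*

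$$
\|\mathcal Af\|_{L^2_t}\le\|f\|,\qquad \Big|\Big\langle\int_I\mathcal Au\,dt,\int_{I'}\mathcal Aw\,dt\Big\rangle\Big|\le|I|^{-1/4}[1_Iu][1_{I'}w]\tag{3.5}
$$

*for all vectors $f$, all $I\sim I'$ and all step functions $u,w$. Then*

$$
\Big|\int\langle\mathcal Au,w\rangle dt\Big|\lesssim[u]^{9/10}\|\mathcal Au\|_{L^2_t}^{1/10}[w].
$$

**Proof.** The squares $I\times I'$ with $I\sim I'$ partition the plane, apart from products of equal or adjacent unit intervals. Let $\alpha=\sup_E\|\int_E\mathcal A\,dt\|<\infty$, where $E$ ranges over intervals.

Fix $T$, and for each pair $I\sim I'$ of length $T$ choose subintervals $E\subset I$ and $E'\subset I'$. We claim that

$$
\sum_{I\sim I',\,|I|=T}\Big|\Big\langle\int_E\mathcal Af,\int_{E'}\mathcal Af\Big\rangle\Big|\lesssim T^{-1/8}(1+\alpha)\|f\|^2.\tag{3.6}
$$

Split the pairs into $O(1)$ families $(I_n,I_n')$ in which the $I_n$ do not touch each other, and neither do the $I'_n$. Let $A_n,A_n'$ be the integrals of $\mathcal A$ over $E_n,E_n'$. Multiply the $A_n$ by unimodular constants so that the terms are nonnegative. Put $\mathbf Af=(A_nf)_n$ and $\mathbf A'f=(A'_nf)_n$.

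Group the off-diagonal entries of $\mathbf A\mathbf A^*$ by the square of the partition containing $I_n\times I_m$. Applying (3.5) for $\mathcal A^*$ at all scales at least $T$ gives

$$
\mathbf A\mathbf A^*=\operatorname{diag}(A_nA_n^*)+O(T^{-1/4})
$$

in operator norm. The same holds for $\mathbf A'$. With $\mathbf C=\operatorname{diag}(A_n^*)\mathbf A'$, it follows that

$$
\|\mathbf A'^*\mathbf A\|^2\le\|\mathbf C\|^2+CT^{-1/4}(1+\alpha^2),\qquad \|\mathbf C\mathbf C^*\|\le\sup_n\|A_n^*A_n'\|^2+CT^{-1/4}\alpha^2 .
$$

Since $\|A_n^*A_n'\|\le T^{-1/4}$, this proves (3.6). Expanding $\|\int_E\mathcal Af\|^2$ over the partition now gives $\alpha^2\lesssim1+\alpha$. Hence $\alpha\lesssim1$.

Let $J_l$ be the intervals of $w$, and expand $\sum_l\|\int_{J_l}\mathcal Au\|^2$ over the partition. The near-diagonal part is $O(\|\mathcal Au\|_2^2)$, and $\|\mathcal Au\|_2\le[u]$. Each pair $I\sim I'$ contributes for at most one $l$. By the Cauchy–Schwarz inequality, the pairs of length $T$ contribute $O(T\|\mathcal Au\|_2^2)$.

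These pairs also contribute $O(T^{-1/8}[u]^2)$. Indeed, (3.6) applies to the pairs whose convex hull lies inside one step of $u$. For the other pairs we use (3.5), noting that each step meets only $O(1)$ of their hulls.

The geometric mean of the two bounds, with weights $1/10$ and $9/10$, is $T^{-1/80}[u]^{9/5}\|\mathcal Au\|_2^{1/5}$. This is summable in $T$. $\square$

**Lemma 3.3.** *For $n$ in a finite set, let $(G_n,g_{1,n},g_{2,n})$ and $(G_n,g_{2,n},g_{1,n})$ be uniformly admissible. Let $a_n,u_n,w_n$ be step waves with phases $G_n/\epsilon,g_{1,n},g_{2,n}$ and spectra in $B(0,\rho)$. Assume that $\epsilon^{1/2}[a_n]\le A$, and that the intervals of $u_n$ and those of $w_n$ do not depend on $n$.*

*With $[u]^2=\sum[u_n]^2$ and $[w]^2=\sum[w_n]^2$, we have*

$$
\Big|\sum_n\int a_nu_n\bar w_n\,dxdt\Big|\lesssim\log^2(2/\epsilon)\,(A[u])^{9/10}\Big(\sum_n\|a_nu_n\|_{L^2_{t,x}}^2\Big)^{1/20}[w].
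$$

*The same bound holds with $u$ and $w$ exchanged on the right.*

**Proof.** Let $A=1$, and on $\ell^2_nL^2$ put

$$
\mathcal A(t)=\bigoplus_ne^{itg_{2,n}(D)}\chi_\rho\,a_n(t)\,\chi_\rho e^{-itg_{1,n}(D)}.
$$

We verify (3.5) after division by $C\log^2(2/\epsilon)$. It suffices to treat one block. The first inequality is Lemma 2.2(3) with $d\sim1/\epsilon$.

For the second, let $f$ be a step function supported in an interval of length $T$. By Lemma 2.1(1), its Fourier transform in time satisfies

$$
\int_{|\sigma|\le1/T}\|\hat f\|\,d\sigma+\sup_\mu\int_{|\sigma|\sim\mu}\|\hat f\|\,d\sigma\lesssim[f].
$$

Put $L=2T/\epsilon$ and truncate at $|\sigma|=L^8$. Each step wave supported in $I$ or $I'$ becomes a superposition of modulated free waves of total norm $O([\cdot]\log L)$, plus an error of size $O(L^{-4}[\cdot])$ in $L^2_{t,x}$.

Insert bump functions equal to $1$ on $I$ and on $I'$. By Bernstein's inequality, the terms containing an error are $O(T^{-1/2})$. By Lemma 3.1, the main term is

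$$
O(T^{-1/2}\log^4L)=O(T^{-1/4}\log^4(2/\epsilon)).
$$

The adjoint is treated in the same way, because $\bar a_n$ has phase $-G_n(-\xi)/\epsilon$. Now apply Lemma 3.2 to $\mathcal A$ and to $\mathcal A^*$. $\square$

## 4. Trilinear estimates

To allow rescaling, we consider phases

$$
h_j=\pm(m^2+c_j^2|\xi|^2)^{1/2},\qquad c_j\in\{c,1\},\quad 0\le m\le1 .
$$

When $m=0$, all frequencies are assumed nonzero. Complex conjugation reverses the sign of a phase. Every trilinear integral can therefore be written as $\int au\bar w$, with phases $h_0,h_1,h_2$ and with any chosen factor in the role of $a$. For frequencies $k$, $\xi$ and $\eta=k+\xi$, put

$$
\Omega=h_0(k)+h_1(\xi)-h_2(\eta),\qquad \ell_j=h_j/c_j^2 .
$$

Each $h_j$ and $\ell_j$ is evaluated at its own frequency. Since $\nabla h_j(\xi)=\xi/\ell_j$, we have

$$
\mathbf N:=(\nabla h_1-\nabla h_0)\times(\nabla h_2-\nabla h_0)=\frac{\ell_0+\ell_1-\ell_2}{\ell_0\ell_1\ell_2}\,\xi\times\eta,\qquad \nabla^2h_j[\mathbf N,\mathbf N]=\frac{|\mathbf N|^2}{\ell_j}.\tag{4.1}
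$$

**Lemma 4.1.**

1. *Let $m=1$, and let all frequencies be $O(P)$. Then $|\Omega|\gtrsim P^{-1}$, unless $\Omega$ is one of the functions (1.3) up to sign and relabeling.*
2. *At a zero of one of these functions, for any $m\in[0,1]$, we have $\ell_0+\ell_1-\ell_2\ne0$.*
3. *If the frequencies at such a zero are collinear, the waves can be labeled so that $\xi,\eta\ne0$ and $\nabla h_0\notin\{\nabla h_1,\nabla h_2\}$. If moreover $\nabla h_1=\nabla h_2$, then $m>0$ and $k\ne0$.*

**Proof.** Part (1) follows from $\Lambda_b\ge\Lambda_e$ and the elementary bound $\Lambda_\sigma(k)+\Lambda_\sigma(\xi)-\Lambda_\sigma(k+\xi)\gtrsim P^{-1}$.

In (2), $|\ell_0+\ell_1-\ell_2|$ equals $c^{-2}-1$ times the sum of the $|h_j|$ with $c_j=c$.

For (3), first let $m=0$. A collinear resonance then requires the two frequencies $\xi,k$ in (1.3) to point in opposite directions. Up to sign, the three velocities are $(1,-1,c)$ or $(1,c,-c)$, and these are distinct.

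Now let $m>0$. If the velocities are distinct, at most one frequency vanishes, and we call it $k$. Otherwise label the waves so that $\nabla h_1=\nabla h_2=V$.

- We have $V\ne0$, because $\Omega\ne0$ when all frequencies vanish.
- If $\nabla h_0=V$, then $0=k+\xi-\eta=(\ell_0+\ell_1-\ell_2)V$, which contradicts (2).
- If $k=0$, then $\xi=\eta$ and $\ell_1=\ell_2$. This forces $h_1=h_2$, so $|\Omega|=m$, again a contradiction. $\square$

We consider the following configurations. The spectra of $u$ and $w$ lie in $D_1$ and $D_2$, and that of $a$ may be restricted to $D_0=D_2-D_1$.

**Type A.** The sets $D_1,D_2$ are sufficiently small balls about a collinear resonance, labeled as in Lemma 4.1(3). We speak of type A1 if $\nabla h_1\ne\nabla h_2$ at that resonance, and of type A2 otherwise. We set $R=P=1$.

**Type B.** Here $h_0=\Lambda_e$ and $h_1=h_2=\Lambda_b$. The sets $D_1,D_2$ are cubes of a small fixed side $\rho_0$, on which

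$$
|\xi|\sim|\eta|\sim P,\qquad \langle k\rangle\sim\lambda\le P/C_0,\qquad |\Omega|\lesssim\rho_0 .
$$

The constant $C_0$ is large. We divide all frequencies and phases by $\lambda$, so that $m=1/\lambda$, and we set $R=P/\lambda$. Since $\Omega$ is small, we then have $|\eta|-|\xi|\sim1$.

Define the squares of Section 2 using the line through the center of $D_1$. Let $\nu=(\Gamma,\Gamma')$ be a Whitney pair of side $\theta/R$ with $u_\Gamma,w_{\Gamma'}\ne0$. Then $\theta\lesssim1$, and $\theta$ is small in type A. Take as a new axis any line within an angle $O(\theta/R)$ of the directions in $\Gamma$. On the interacting frequencies,

$$
|k'|,|\xi'|,|\eta'|\lesssim\theta,\qquad |\xi\times\eta|\sim R\theta,\qquad |\partial_1h_0-\partial_1h_j|\sim1\quad(j=1,2),\tag{4.2}
$$

$$
|\ell_0|\sim|\ell_0+\ell_1-\ell_2|\sim1,\qquad |\ell_1|\sim|\ell_2|\sim R,\tag{4.3}
$$

$$
\Omega=\Phi(\xi_1,\eta_1)+O(\theta^2),\qquad |\partial_{\xi_1}\Phi|\sim|\partial_{\eta_1}\Phi|\sim1.\tag{4.4}
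$$

Here $\Phi$ is the value of $\Omega$ at $\xi'=\eta'=0$. In type A these relations follow from Lemma 4.1 and continuity. In type B we use $c<1$, $k_1\sim1$ and $\ell_0+\ell_1-\ell_2=\Omega+(c^{-2}-1)h_0$.

For $\mu=M\theta^2$ with $M=1,2,4,\dots$, define

$$
F_{\nu,\le\mu}=Q_{\le\mu}w_{\Gamma'}\,\overline{Q_{\le\mu}u_\Gamma},\qquad F_{\nu,\mu}=F_{\nu,\le\mu}-F_{\nu,\le\mu/2},
$$

with the convention $F_{\nu,\le\theta^2/2}=0$. Telescoping gives

$$
\int\bar a\bar uw=\sum_{\nu,\mu}(I_{\nu,\mu}+J_{\nu,\mu}),\qquad I_{\nu,\mu}=\int\overline{Q_{\le\mu}a}\,F_{\nu,\mu},\qquad J_{\nu,\mu}=\int\overline{Q_\mu a}\,F_{\nu,\le\mu/2}.
$$

**Lemma 4.2.** *For sufficiently small $\delta>0$, step waves in configurations of types A and B satisfy*

$$
\sum_{\nu,\mu}|I_{\nu,\mu}|\lesssim P^{2/3}\|a\|_{(\delta)}\|u\|_{(\delta)}\|w\|_{(\delta)} .
$$

*In types A1 and B, the same bound holds for $\sum|J_{\nu,\mu}|$.*

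**Proof.** Fix $\nu$, and take the axis through the center of $\Gamma$. For now, let $u$ and $w$ have spectra over $\Gamma$ and $\Gamma'$. Let $\mathcal I$ denote $I_{\nu,\mu}$, or $J_{\nu,\mu}$ in types A1 and B.

*A bound with gains.* Cut the spectra of $u$ and $w$ into boxes whose sides are a small fixed multiple of $(\theta^2,\theta,\theta)$. Only pairs with $|\Phi|\lesssim\mu$ contribute to $\mathcal I$. By (4.4), these pairs split into $O(M)$ families in which each box occurs at most once. We now discard the modulation cutoffs.

Write $(u_n,w_n)$ for the pieces in one family, and let $a_n$ be the restriction of $a$ to the difference of their boxes. Choose $\xi^0,\eta^0$ in the spectra of $u_n,w_n$, and put

$$
k^0=\eta^0-\xi^0,\qquad V=\nabla h_1(\xi^0),\qquad L=\operatorname{diag}(\theta^2,\theta,\theta).
$$

Center the frequencies at these points, and pass to the variables $\theta^2t/R$ and $L(x-tV)$. The phases become $G/\epsilon,g_1,g_2$, where $\epsilon=1/R$ and

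$$
\begin{aligned}
G(y)&=\theta^{-2}\big(h_0(k^0+Ly)-V\cdot Ly\big),\\
g_1(y)&=R\theta^{-2}\big(h_1(\xi^0+Ly)-V\cdot Ly\big),\\
g_2(y)&=R\theta^{-2}\big(h_2(\eta^0+Ly)-V\cdot Ly\big).
\end{aligned}
$$

Their derivatives are bounded, by (4.2) and the estimate $|\nabla^ih_j|\lesssim R^{1-i}$ for $j=1,2$. The vector in (3.1) is $\mathbf n=\pm RL^{-1}\mathbf N$. By (4.1)–(4.3), we have $|\mathbf N|\sim\theta/R$ and

$$
|\nabla^2g_j(0)[\mathbf n,\mathbf n]|=R^3\theta^{-2}|\mathbf N|^2/|\ell_j|\sim1 .
$$

Keep the $L^2_x$ norms of $u_n,w_n$, and multiply $a_n$ by $R/\theta^2$. This leaves the integral unchanged. It multiplies $[a_n]$ by $R$ and $\|a_nu_n\|_2$ by $R^{1/2}/\theta$. Lemma 3.3 gives

$$
|\mathcal I|\lesssim MR^{1/2}\log^2(2R)\,\Xi^{1/10}[a][u][w].\tag{4.5}
$$

Here $\Xi$ is the supremum, over families and shifts, of

$$
\min\Big\{\frac{(\sum_n\|a_nu_n\|_2^2)^{1/2}}{\theta[a][u]},\ \frac{(\sum_n\|a_nw_n\|_2^2)^{1/2}}{\theta[a][w]}\Big\}.
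$$

We estimate $\Xi$ in three ways. First, Lemma 2.2(3) and (4.2) give

$$
\Xi\lesssim\alpha_\nu:=\sup_B\frac{\|1_Ba^\natural\|_{L^1_{k'}L^2_{k_1}}}{\theta[a]}\lesssim1,
$$

where $B$ ranges over the plates of Lemma 2.4 with the present axis and scale. Splitting the Whitney pairs into $O(R^2)$ separated families, that lemma yields $\sum_\nu\alpha_\nu^{20}\lesssim R^2$.

Second, suppose that the spectrum of $u$ or $w$ lies over a subsquare of relative side $\varrho$. Then $\Xi\lesssim\varrho$, by Lemma 2.2(3) with an axis through that subsquare.

Third, let $I_j,f_j$ be the steps of $u$, and restrict $a$ to $|k'|\lesssim\theta$. By Bernstein's inequality in $x_1$ and Lemma 2.2(2),

$$
\sum_n\|a_nu_n\|_2^2\lesssim\theta^2R^{1/2}\sum_j\|1_{I_j}a\|_{L^4_{t,x'}L^2_{x_1}}^2\|f_j\|_2^2\lesssim\theta^2R^{1/2}[a]_4^2[u]_4^2 .
$$

The same holds for $w$, and $[\cdot]_4\le\|\cdot\|_{(1/2)}$. Taking a geometric mean in (4.5), we obtain, with $\kappa_0=1/80$,

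$$
|\mathcal I|\lesssim(MP)^C(\varrho\alpha_\nu)^{\kappa_0}\|a\|_{(\kappa_0)}\|u\|_{(\kappa_0)}\|w\|_{(\kappa_0)} .\tag{4.6}
$$

*A bound with decay in $M$.* We claim that

$$
|\mathcal I|\lesssim R^{1/2}\log^2(2R)\min(1,P^CM^{-1/2})[a][u][w].\tag{4.7}
$$

For $M=1$ this is (4.5). For $M>1$, each term of $I_{\nu,\mu}$ contains $Q_\mu u$ or $Q_\mu w$. We place this factor in $L^2_{t,x}$ and apply Lemma 2.2(3) to the other two. The resulting constant is $\mu^{-1/2}\theta=M^{-1/2}$.

For $J_{\nu,\mu}$ we place $Q_\mu a$ in $L^2_{t,x}$. In type A1, Lemma 2.2(3) applied to $u,w$ again gives $M^{-1/2}$.

In type B, cut $\xi_1$ and $\eta_1$ into intervals of length $\mu$. By (4.4), each interval has $O(1)$ partners. Lemma 2.2(2) then gives the constant $R^{1/2}\min(1,\mu^{-1/2})$, which proves (4.7) if $\theta\ge P^{-2}$. If $\theta<P^{-2}$, we also have

$$
\partial_1h_2-\partial_1h_1\ge C^{-1}m^2R^{-3}-C\theta^2R^{-2}\gtrsim P^{-3}.
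$$

Lemma 2.2(3) then gives the constant $P^{3/2}M^{-1/2}$. This proves (4.7).

*Summation.* Take the geometric mean of (4.7) and (4.6), with a sufficiently small weight on the latter. For some $\kappa>0$ this gives

$$
|\mathcal I|\le B_M(\varrho\alpha_\nu)^\kappa\|a\|_{(\kappa)}\|u\|_{(\kappa)}\|w\|_{(\kappa)},\qquad \sum_MB_M\lesssim P^{3/5}.
$$

Let $1/r=1-\kappa/20$ and $\delta<\kappa/20$. For fixed $M$ and $a$, Lemma 2.3 controls $|\mathcal I|/\alpha_\nu^\kappa$ in $\ell^r_\nu$. Moreover $\|\alpha_\nu^\kappa\|_{\ell^{r'}}\lesssim R^{\kappa/10}$. Hölder's inequality and summation over $M$ finish the proof. $\square$

**Remark 2.** Type A2 is the space-time resonant case. There the argument above gives no decay in $M$ for $J_{\nu,\mu}$. We replace it by a cancellation between positive and negative modulations.

Fix a finite family of configurations of type A2 with $m=1$, closed under conjugation. For a wave $a$, define

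$$
\|a\|_*=\sup\Big\{\Big|\int\bar a\bar uw\Big|:\|u\|_{(\delta)},\|w\|_{(\delta)}\le1\Big\}.
$$

The supremum is over step waves in those configurations whose phase $h_0$ is the phase of $a$. This seminorm is translation invariant, and it does not increase when $a$ is restricted to a time interval.

**Lemma 4.3.** *Let $\delta$ be sufficiently small, and let $2<p<3$ with $p(1-\delta)<2$. Then $\|a\|_*\lesssim\|a\|_{V^{p'}}$. Moreover, in each configuration of the family,*

$$
\|\mathcal D_{h_0}(w\bar u)\|_{V^p}+\|\mathcal D_{h_0}(w\bar u)\|_*+\|\mathcal D_{h_0}(w\bar u)\|_{L^2_tL^{12}_x}\lesssim\|u\|_{(\delta)}\|w\|_{(\delta)} .
$$

**Proof.** We regard $F_{\nu,\mu}$ as a wave with phase $h_0$, and put

$$
S_{\nu,\mu}=(\partial_t+ih_0(D))^{-1}(1-Q_{\le\mu})F_{\nu,\mu}.
$$

*Step 1: one Whitney pair.* Let $u,w$ have spectra over $\Gamma,\Gamma'$, and take any axis allowed in (4.2). The function $F_{\nu,\mu}$ is a sum of at most two products $w^\mu\overline{u^\mu}$, whose factors have modulation $O(\mu)$. Let $\mathcal G$ be the supremum, over these products and over shifts of their factors, of

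$$
\big\|\,\|u^\mu\|_{L^2_{x_1}}\|w^\mu\|_{L^2_{x_1}}\big\|_{L^2_{t,x'}} .
$$

Suppose that the slices $\xi_1=\text{const}$ of one of the spectra have diameter $O(\varrho\theta)$, where $\varrho\le1$. Then

$$
\mathcal G\lesssim\min\big([u]_4[w]_4,\ M^{-1/4}[u][w],\ \varrho^{1/2}[u][w]\big).\tag{4.8}
$$

The first bound is Lemma 2.2(2). The second also uses $\|Q_\mu u\|_{L^4_{t,x'}L^2_{x_1}}\lesssim\theta^{1/2}\mu^{-1/4}[u]$.

For the third, note that $\nabla_{\xi'}h_j=(\partial_1h_j)\,\xi'/\xi_1$. The numbers $\partial_1h_1$ and $\partial_1h_2$ are close to a common nonzero value, so the transverse velocities of $u$ and $w$ differ by $\sim\theta$. Use Plancherel's theorem in $x_1$ and cut each slice into $O(1)$ pieces. The bound then follows from the two-dimensional case of Lemma 2.2(3).

Clearly $\|F_{\nu,\mu}\|_{L^2_{t,x'}L^1_{x_1}}\lesssim\mathcal G$. We next show that

$$
\|(1-Q_{\le\mu'})S_{\nu,\mu}\|_{L^2_{t,x'}L^\infty_{x_1}}\lesssim\mathcal G\qquad\text{for all }\mu'\in2^{\mathbb Z}.\tag{4.9}
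$$

Let $\tilde\mu=\max(\mu,\mu')$. The multiplier applied to $F_{\nu,\mu}$ is

$$
\frac{(1-\chi(\sigma/\mu))(1-\chi(\sigma/\mu'))}{i\sigma}=\int\varphi(\tilde\mu s)e^{-is\sigma}ds .
$$

Here $\varphi$ is smooth and rapidly decreasing on each closed half-line, with uniform bounds. Also $\sigma=\Omega+\sigma_w-\sigma_u$, where $\sigma_u,\sigma_w$ are the modulations of the two factors.

By (4.4) and the implicit function theorem,

$$
\sigma=A(\xi_1,\eta_1)(\eta_1-\gamma(\xi_1))+\tilde\mu\,\mathsf r,\qquad |A|\sim|\gamma'|\sim1 .
$$

The function $\mathsf r$ is smooth, with uniform bounds, in the bounded variables $(\xi_1,\eta_1,\xi'/\theta,\eta'/\theta,\sigma_u/\tilde\mu,\sigma_w/\tilde\mu)$. The multiplier therefore equals

$$
\int\Big\{|A|^{-1}\varphi(\tilde\mu s/A)e^{-i\tilde\mu s\mathsf r/A}\Big\}e^{-is(\eta_1-\gamma(\xi_1))}ds .
$$

Expand the braces in a Fourier series in those variables. The coefficients decay rapidly, uniformly in $s$, and each exponential merely shifts $u^\mu$ and $w^\mu$. Each term of the series is bounded pointwise by

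$$
\int|w^\mu(t,x_1-s,x')|\,|e^{-is\gamma(D_1)}u^\mu(t,x_1,x')|\,ds\lesssim\|w^\mu\|_{L^2_{x_1}}\|u^\mu\|_{L^2_{x_1}},
$$

by Plancherel's theorem in $s$. This proves (4.9).

Now let $\mu_2\gtrsim\mu$, and cut $\xi_1,\eta_1$ into intervals of length $\mu_2$. By (4.4) and Bernstein's inequality,

$$
\|Q_{\mu_2}F_{\nu,\mu}\|_{L^2_{t,x}}\lesssim\mu_2^{1/2}\mathcal G,\qquad \|Q_{\mu_2}F_{\nu,\mu}\|_{L^\infty_tL^2_x}\lesssim\mu_2^{1/2}\theta[u][w].
$$

Hence $\theta\|S_{\nu,\mu}\|_{L^2_{t,x}}\lesssim\mathcal G$. For fixed $r\in(2,p)$, Lemma 2.1(4) gives

$$
\|S_{\nu,\mu}\|_{V^r}\lesssim\sum_{\mu_2\gtrsim\mu}(\theta^2/\mu_2)^{\frac12-\frac1r}\mathcal G^{2/r}([u][w])^{1-2/r}\lesssim\mathcal G^{2/3}([u][w])^{1/3}.
$$

For $\vartheta\le\theta$, let $\Pi$ be the smooth projection to $|k'|\lesssim\vartheta$, chosen to act as the identity when $\vartheta=\theta$. Put

$$
\mathcal M=\|\Pi F_{\nu,\mu}\|_{L^2_{t,x'}L^1_{x_1}}+\sup_{\mu'}\|\Pi(1-Q_{\le\mu'})S_{\nu,\mu}\|_{L^2_{t,x'}L^\infty_{x_1}}+\|\Pi S_{\nu,\mu}\|_{V^r}+\theta\|\Pi S_{\nu,\mu}\|_{L^2_{t,x}}.
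$$

We have shown that $\mathcal M\lesssim\mathcal G^{2/3}([u][w])^{1/3}$. We may also cut $\xi'$ and $\eta'$ into squares of side $\vartheta$, each of which has $O(1)$ partners. Then (4.8) gives $\mathcal M\lesssim(\vartheta/\theta)^{1/3}[u][w]$. A geometric mean of these four bounds yields

$$
\mathcal M\lesssim M^{-1/24}(\varrho\vartheta/\theta)^{1/12}\|u\|_{(1/12)}\|w\|_{(1/12)} .
$$

*Step 2: summation.* Now let $u,w$ be general, with $\|u\|_{(\delta)},\|w\|_{(\delta)}\le1$. Put $\beta_\nu=\sum_\mu\sup(\theta/\vartheta)^{1/12}\mathcal M$, where the supremum is over $\vartheta$ and the axis. For $\delta<1/25$, Lemma 2.3 gives $\|\beta\|_{\ell^{25/24}}\lesssim1$.

Let $\tilde u,\tilde w$ be another normalized pair, in a configuration with the same $h_0$. Since $|k|\gtrsim1$, the spectra of the terms indexed by $\nu$ and $\tilde\nu$ can meet only if their axes form an angle $O(\max(\theta,\tilde\theta))$. For each $\nu$, there are $O(4^j)$ such indices $\tilde\nu$ with $\tilde\theta=2^{-j}\theta$. Since $2/25<1/12$, Hölder's inequality gives

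$$
\sum\Big(\frac{\min(\theta,\tilde\theta)}{\max(\theta,\tilde\theta)}\Big)^{1/12}\beta_\nu\tilde\beta_{\tilde\nu}\lesssim1,\tag{4.10}
$$

where the sum is over these pairs.

Suitable finite sums $F=\sum F_{\nu,\mu}$ converge to $w\bar u$ in $L^2_{t,x}$. It is therefore enough to prove uniform bounds for finite sums. Write

$$
F=F^1+F^2,\qquad F^1=\sum Q_{\le\mu}F_{\nu,\mu},\qquad F^2=(\partial_t+ih_0)S,\qquad S=\sum S_{\nu,\mu}.
$$

By Lemmas 4.2 and 2.1,

$$
\Big|\int\bar aF^1\Big|\lesssim\|a\|_{V^p},\qquad \|\mathcal D_{h_0}F^1\|_{V^{p'}}\lesssim1 .\tag{4.11}
$$

In a pairing of two terms, we take the axis and the width of the smaller Whitney pair and insert $\Pi$ on both sides. Expanding the squared norm of each increment of the profile of $S$ in this way, we deduce $\|S\|_{V^r}\lesssim1$ from (4.10).

In $\int\bar S\tilde F^2$, we move the modulation cutoff of $\tilde F^2$ onto $S$ and pair $L^\infty_{x_1}$ with $L^1_{x_1}$. Then (4.10) gives $|\int\bar S\tilde F^2|\lesssim1$. Together with (4.11) for $\tilde F^1$, this shows that $\|S\|_*\lesssim1$.

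By Bernstein's inequality in $x'$, the $\nu$-th part of $S$ is $O(\theta\beta_\nu)$ in $L^2_tL^\infty_x$. It is also $O(\theta^{-1}\beta_\nu)$ in $L^2_{t,x}$. There are $O(\theta^{-2})$ pairs at scale $\theta$, so

$$
\|S\|_{L^2_tL^{12}_x}\lesssim\sum_\nu\theta^{2/3}\beta_\nu\lesssim1 .
$$

For a step wave $a$, integration over each step gives $|\int\bar aF^2|\le[a]_{r'}\|S\|_{V^r}$. Since $p'<r'$, this and (4.11) prove $\|a\|_*\lesssim\|a\|_{V^{p'}}$. Finally,

$$
\mathcal D_{h_0}F=\big(\mathcal D_{h_0}F^1-e^{-ith_0(D)}S(0)\big)+S .
$$

The term in parentheses is bounded in $V^{p'}$, and hence in all three norms. $\square$

We put $\|w\|_Y=\|w\|_{V^p}+\|w\|_*$. For a large fixed $P_*$, we define

$$
\|w\|_{X_P}=\begin{cases}\|w\|_Y+\|w\|_{L^2_tL^{12}_x},&P\le P_*,\\ \|w\|_{V^{p'}},&P>P_*.\end{cases}
$$

The family of configurations of type A2 is chosen in the next proof. We take $P_*$ so large that $\|w_P\|_*=0$ for $P>P_*$. By Lemmas 2.2 and 4.3,

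$$
\|w_P\|_Y+P^{-C}\|w_P\|_{L^2_tL^{12}_x}\lesssim\|w_P\|_{X_P}\lesssim\|w_P\|_{V^{p'}} .\tag{4.12}
$$

Smooth frequency cutoffs are bounded in these norms. So are the Riesz transforms, since $\|\cdot\|_*$ involves only frequencies in a compact set not containing $0$.

**Lemma 4.4.** *There are $p\in(2,3)$ and $C_1$ with the following property. Let $w_j$, $j=0,1,2$, have bounded time support, phases in $\{\pm\Lambda_e,\pm\Lambda_b\}$ and spectra in $\langle\xi\rangle\sim P_j$. Put $P=\max P_j$. Then, for $h\in\{\Lambda_e,\Lambda_b\}$,*

$$
\Big|\int w_0w_1w_2\,dxdt\Big|\lesssim P^{C_1}\prod_j\|w_j\|_Y,\tag{4.13}
$$

$$
\|\mathcal D_h\Delta_{P_0}(w_1w_2)\|_{X_{P_0}}\lesssim P^{C_1}\|w_1\|_Y\|w_2\|_Y .\tag{4.14}
$$

*If $w_0$ has phase $\pm\Lambda_e$, $w_1$ and $w_2$ have phases $\pm\Lambda_b$, and $P\ge C_0P_0$, then*

$$
\Big|\int w_0w_1w_2\,dxdt\Big|\lesssim P_0^{C_1}P^{3/4}\prod_j\|w_j\|_{V^p}.\tag{4.15}
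$$

**Proof.** Except in type A2, we prove bounds for step waves in terms of $\|\cdot\|_{(\delta)}$, with $\delta$ small. We then fix $p>2$ with $p(1-\delta)<2$.

Let $2/r=1-\delta$. If $|\Omega|\ge\mu$ on the spectra, then one factor has modulation $\gtrsim\mu$. We place it in $L^r_tL^2_x$ and the other two in $L^{2r'}_tL^4_x$. We refer to this as the *nonresonant estimate*. Let $\lambda=\min P_j$. There are four regions.

**(I)** *$\Omega$ is not of the form (1.3), or $P\ge C_0\lambda$; in either case we exclude region (II).* Here $|\Omega|\gtrsim P^{-1}$, by Lemma 4.1(1) and because $c<1$. The nonresonant estimate and Lemma 2.2(1) give the constant $P^C$.

**(II)** *$P\ge C_0\lambda$, the low wave has phase $\pm\Lambda_e$, and the high waves have phases $\pm\Lambda_b$.* Cut the two high spectra into cubes of side $\rho_0$. There are $O(P^3)$ cubes, each with $O(\lambda^3)$ partners. Summation over them costs $\lambda^3P^{3\delta}$.

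On one cube, interpolation between parts (1) and (2) of Lemma 2.2 bounds the $L^{2r'}_tL^4_x$ norm by $P^{1/4+C\delta}\|\cdot\|_{(\delta)}$. Pairs of cubes on which $|\Omega|\ge\rho_0$ therefore give the constant $\lambda^CP^{1/2+C\delta}$.

After conjugation and relabeling, every other pair is of type B. There Lemma 4.2 gives the constant $\lambda^CP^{2/3}$. For small $\delta$, this proves (4.15).

**(III)** *$\Omega$ is of the form (1.3), $P<C_0\lambda$, and $P$ is large.* Rescale by $P$. Then $m=1/P$, and the frequencies lie in a fixed annulus. At $m=0$, each frequency triple is nonresonant, a noncollinear resonance, or of type A1.

- Near a nonresonant triple, the argument of (I) applies.
- Near a noncollinear resonance, (4.1) and Lemma 4.1(2) allow us to use Lemma 3.3 with $\epsilon=1$. We estimate $\|au\|_2\lesssim[a]_4[u]_4$ and $\|aw\|_2\lesssim[a]_4[w]_4$ by Lemma 2.2(2), and take a geometric mean.
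- In type A1, we use Lemma 4.2.

The neighborhoods, and the constants in the last two cases, are uniform for small $m$. By compactness, we obtain the constant $P^C$ in the original variables.

**(IV)** *The remaining cases, in which $P$ is bounded.* We argue as in (III), with $m=1$ and smooth partitions of unity. The only new possibility is type A2. The finitely many configurations of this type that occur, together with their conjugates, define $\|\cdot\|_*$. For them, (4.13) holds by definition.

This proves (4.13). The seminorm $\|\cdot\|_*$ was used only for the factor $a$ in type A2. Hence Lemma 2.1(3) bounds every contribution to (4.14) in $V^{p'}$, except when the output plays the role of that factor. In that case we use Lemma 4.3. $\square$

## 5. Proof of Theorem 1.1

For small $n$, the system (1.1) is symmetrizable hyperbolic. By [19], it is locally well-posed in $H^N$, higher regularity persists, and a solution continues as long as its $H^N$ norm stays small. Mollification preserves (1.2). It thus suffices to prove an a priori bound for $H^\infty$ solutions on $[0,T]$. Negative times follow by time reversal.

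Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=1-\mathbb Q$. Define $U=(U_e,U_b)$ by

$$
U_e=\mathbb Q(v-i\Lambda_eE),\qquad U_b=\mathbb P(\Lambda_bv-iE).
$$

By (1.2), we have $v\cdot\nabla v+v\times B=\frac12\nabla|v|^2$. Therefore

$$
\begin{aligned}
(\partial_t+i\Lambda_e)U_e&=-\nabla\big(\tfrac12|v|^2+H(n)-c^2n\big)-i\Lambda_e\mathbb Q(nv),\\
(\partial_t+i\Lambda_b)U_b&=-i\,\mathbb P(nv),
\end{aligned}\tag{5.1}
$$

where

$$
v=\operatorname{Re}U_e+\Lambda_b^{-1}\operatorname{Re}U_b,\qquad n=\Lambda_e^{-1}\operatorname{div}\operatorname{Im}U_e .
$$

The $H^N$ norms of $U$ and $(n,v,E,B)$ are equivalent.

For use in Section 6, we include a frequency weight. Let $\varpi$ be radial and nondecreasing, with $1\le\varpi\le2\langle\xi\rangle$ and $|\partial^\beta\varpi|\le C_\beta\varpi\langle\xi\rangle^{-|\beta|}$ for fixed constants $C_\beta$. For Theorem 1.1 one may take $\varpi=1$. Put $\mathcal W=\langle\xi\rangle^N\varpi$ and $Z=\mathcal W(D)U$.

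Restrict all functions to $[0,T]$, and define

$$
\mathcal N=\|Z\|_{L^\infty_tL^2_x}+\sup_PP^{N-K}\|U_P\|_{X_P}+\Big(\sum_P\|Z_{b,P}\|_{V^p}^2\Big)^{1/2}.
$$

Here $K$ is fixed with $K(1-p'/p)\ge C_1+2$, and $N$ is large compared with $K$. The quantity $\mathcal N$ is continuous in $T$, and it is $O(\|Z(0)\|_2)$ as $T\to0$. We shall prove that, when $\mathcal N$ is small,

$$
\mathcal N\lesssim\|Z(0)\|_2+\mathcal N^{3/2}.\tag{5.2}
$$

**Step 1: the norms $X_P$.** For $P>P_*$, interpolate between $V^{p'}$ and $L^\infty_tL^2_x$. This gives, for all $P$,

$$
\|U_P\|_Y\lesssim\mathcal NP^{-N+Kp'/p}\le\mathcal NP^{-N+K-C_1-2}.\tag{5.3}
$$

Put $\Theta(t)=\|U(t)\|_{W^{\lfloor N/2\rfloor,12}}$. By (4.12) and Sobolev embedding,

$$
\|\Theta\|_{L^2_t}+\|\Theta\|_{L^\infty_t}\lesssim\mathcal N .\tag{5.4}
$$

The quadratic terms of (5.1) contain at most one derivative. By (4.14) and (5.3), their Duhamel integrals are $O(\mathcal N^2P^{K-N})$ in $X_P$. The higher-order terms are $O(\Theta^2\mathcal N)$ in $H^{N-1}$, and hence $O(\mathcal N^3)$ in $L^1_tH^{N-1}$. Thus

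$$
\sup_PP^{N-K}\|U_P\|_{X_P}\lesssim\|Z(0)\|_2+\mathcal N^2 .\tag{5.5}
$$

**Step 2: the highest derivatives of $U_b$.** For a large constant $C_2$, put

$$
T_fg=\sum_{P\ge C_2}f_{\le P^{1/10}}\,g_P .
$$

In the remainder $fg-T_fg-T_gf$, the larger input frequency is at most a constant times the tenth power of the smaller one. By (4.14) and (5.3), the remainder in $nv$ contributes $O(\mathcal N^2)$ to the last norm in $\mathcal N$, provided $N$ is large.

To the term $T_n\Lambda_b^{-1}\operatorname{Re}U_b$ we apply (4.15) and Lemma 2.1(3). Its contribution to $\|Z_{b,P}\|_{V^p}$ is

$$
O\Big(\mathcal NP^{-1/4}\sum_{P'\sim P}\|Z_{b,P'}\|_{V^p}\Big).
$$

The other terms require a normal form. We call $m(k,\xi)$ a *symbol of order $d$* if it is supported where $|\xi|\gtrsim C_2$ and $|k|\lesssim|\xi|^{1/10}$, and if

$$
|\partial_k^\alpha\partial_\xi^\beta m|\lesssim\langle k\rangle^{C(\alpha,\beta)}|\xi|^{d-|\beta|}.
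$$

Let $m[f]g$ be the associated bilinear multiplier, in which $f$ has frequency $k$.

If $f$ is a component of $U$ or $\bar U$, then $m[f]$ is a pseudodifferential operator of class $S^d_{1,0}$. The finitely many seminorms that we need are $O(\Theta)$. They are $O(\Theta^2)$ if $f$ is replaced by the corresponding right side of (5.1), since that right side is $O(\Theta^2)$ in $W^{\lfloor N/2\rfloor-1,6}$.

Write $\mathcal L_j=\partial_t+ih_j(D)$. If $\Omega\ne0$ on the support of $m$, then

$$
\mathcal L_2\big((m/\Omega)[f]g\big)=-i\,m[f]g+(m/\Omega)[\mathcal L_0f]g+(m/\Omega)[f]\mathcal L_1g .\tag{5.6}
$$

Also, by (5.1), $(\partial_t+i\Lambda_\sigma)Z_\sigma=O(\Theta\mathcal N)$ in $H^{-1}$ for $\sigma=e,b$.

The remaining terms in the equation for $Z_b$ have the form $m[f]g$, where $m$ has order $0$ and $g$ is a component of $Z_e$ or $\bar Z_e$. Since $c<1$, we have $|\Omega|\sim|\xi|$, so $m/\Omega$ has order $-1$. The last two terms of (5.6) are therefore $O(\mathcal N^3)$ in $L^1_tL^2_x$.

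For the boundary term $S=(m/\Omega)[f]g$, we use the elementary bound

$$
\|S_P\|_{V^2}\lesssim\|S_P\|_{L^\infty_tL^2_x}+\|S_P\|_{L^2_{t,x}}+\|\mathcal L_2S_P\|_{L^2_{t,x}} .
$$

By (5.4), (5.6) and the gain of one derivative in $S$, the right side is $O(\mathcal N^2)$ in $\ell^2_P$. Altogether,

$$
\Big(\sum_P\|Z_{b,P}\|_{V^p}^2\Big)^{1/2}\lesssim\|Z(0)\|_2+\mathcal N^2 .\tag{5.7}
$$

**Step 3: the highest derivatives of $U_e$.** Define real functions $\phi,\psi$ by

$$
\phi+i\psi=(1-\chi(D))|D|^{-1}\operatorname{div}Z_e .
$$

We write $\mathcal Q$ for any finite sum of quadratic terms of the following two kinds.

- **(a)** Terms $m[f]g$, where $m$ has order $0$, $f$ is a component of $U$ or $\bar U$, and $g$ is a component of $Z$ or $\bar Z$.
- **(b)** Sums over $P\lesssim\lambda^{10}$ of products $f_\lambda g_P$, with $f,g$ as in (a). Smooth multipliers of total size $O(\lambda^C)$ may act on the factors and on the product.

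Both kinds are $O(\Theta\mathcal N)$ in $L^2_x$. For terms of kind (b), (4.13) and (5.3) give

$$
\Big|\int_0^t\langle\mathcal Q,\phi+i\psi\rangle\,ds\Big|\lesssim\mathcal N^3\sum_\lambda\lambda^{C+21K-N}\lesssim\mathcal N^3 .\tag{5.8}
$$

We now paralinearize the first equation of (5.1). Here we use that $\mathbb Qv$ is a gradient, and that $\mathbb Pv$ is one derivative smoother than $U_b$. We obtain

$$
\begin{aligned}
(\partial_t+v\cdot\nabla)\phi-c^{-2}H'(n)\Lambda_e\psi&=\mathcal Q+O(\Theta^2\mathcal N),\\
(\partial_t+v\cdot\nabla)\psi+(1+n)\Lambda_e\phi&=\mathcal Q+O(\Theta^2\mathcal N),
\end{aligned}
$$

with errors measured in $L^2_x$. Put

$$
\gamma_1=(1+n)^{1/2},\qquad \gamma_2=c^{-1}H'(n)^{1/2},\qquad W=\gamma_1\phi+i\gamma_2\psi .
$$

The commutators $[\Lambda_e,\gamma_j]$ have order zero. Hence

$$
(\partial_t+i\Lambda_e+i\mathcal P)W=\mathcal Q+O(\Theta^2\mathcal N),\qquad \mathcal P=(\gamma_1\gamma_2-1)\Lambda_e-iv\cdot\nabla .\tag{5.9}
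$$

The symbol of $\mathcal P$ is real, so $(\mathcal P-\mathcal P^*)W=\mathcal Q+O(\Theta^2\mathcal N)$. Moreover $W-(\phi+i\psi)=O(\Theta\mathcal N)$. Therefore

$$
\frac d{dt}\|W\|_2^2=\operatorname{Re}\langle\mathcal Q,W\rangle+O(\Theta^2\mathcal N^2).
$$

The error term and the terms of kind (b) integrate to $O(\mathcal N^3)$, by (5.4) and (5.8). It remains to treat $\langle m[f]g,W\rangle$.

Suppose first that $g$ is a component of $\bar Z_e$, $Z_b$ or $\bar Z_b$. Then $|\Omega|\sim|\xi|$, so $m/\Omega$ has order $-1$. By (5.6) and (5.9),

$$
\frac d{dt}\langle(m/\Omega)[f]g,W\rangle=-i\langle m[f]g,W\rangle+O(\Theta^2\mathcal N^2).\tag{5.10}
$$

Suppose next that $g$ is a component of $Z_e$. At high frequency, $Z_e=-\nabla|D|^{-1}(\phi+i\psi)$. After changing $m$, we may therefore replace $g$ by $W$, with an error $O(\Theta^2\mathcal N^2)$. In this case

$$
|\Omega|=|\pm\Lambda_\sigma(k)+\Lambda_e(\xi)-\Lambda_e(\xi+k)|\ge\Lambda_e(k)-c|k|\gtrsim\langle k\rangle^{-1}.
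$$

Thus $\mathcal B=(m/\Omega)[f]$ has order $0$. When we differentiate $\langle\mathcal BW,W\rangle$, the only term that could lose a derivative is

$$
-i\langle(\mathcal B\mathcal P-\mathcal P^*\mathcal B)W,W\rangle .
$$

Both symbols are scalar, and that of $\mathcal P$ is real. By the symbolic calculus, $\mathcal B\mathcal P-\mathcal P^*\mathcal B$ has norm $O(\Theta^2)$ on $L^2$. So (5.10) holds in this case too.

The boundary terms in (5.10) are $O(\mathcal N^3)$. We conclude that

$$
\|W(t)\|_2^2\lesssim\|Z(0)\|_2^2+\mathcal N^3 .\tag{5.11}
$$

The low frequencies of $Z_e$ are controlled by (5.5). Hence (5.5), (5.7) and (5.11) prove (5.2).

A continuity argument now gives $\mathcal N\lesssim\|Z(0)\|_2$ for every $T$, so the solution is global. The bounds pass to $H^N$ data by approximation and lower semicontinuity. The $L^2_tW^{1,\infty}$ estimate follows from (5.4). Theorem 1.1 is proved. $\square$

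## 6. Proof of Theorem 1.2

Choose

$$
\varpi(\xi)=1+\sum_{j\ge1}\big(1-\chi(\xi/R_j)\big),
$$

with $R_j$ increasing so rapidly that $\|\mathcal W(D)U(0)\|_2\le2\|U(0)\|_{H^N}$. This weight satisfies the conditions of Section 5 with constants independent of the data, and it tends to infinity. The bound for $\mathcal N$ therefore gives

$$
\lim_{P\to\infty}\sup_{t\ge0}\|U_{>P}(t)\|_{H^N}=0 .\tag{6.1}
$$

For each $P$ and $\sigma\in\{e,b\}$, the profile $e^{it\Lambda_\sigma}U_{\sigma,P}(t)$ has finite $p$-variation on $[0,\infty)$. It therefore converges in $L^2$ as $t\to\infty$. By (6.1), there are $U_\sigma^+\in H^N$ such that

$$
\|U_\sigma(t)-e^{-it\Lambda_\sigma}U_\sigma^+\|_{H^N}\to0 .
$$

The limits satisfy $\mathbb QU_e^+=U_e^+$ and $\mathbb PU_b^+=U_b^+$. Inverting the linear change of unknowns, we obtain an $H^N$ solution of the linearized system to which $(n,v,E,B)$ is asymptotic. Time reversal gives the same conclusion as $t\to-\infty$. Theorem 1.2 is proved. $\square$
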